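\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\Fp}{\mathbb{F}_{p}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\bL}{\overline{\Lambda}}
\newcommand{\head}[1]{\bigskip\noindent\textbf{#1}}
\newcommand{\done}{\hfill$\square$}
\numberwithin{equation}{section}
\begin{document}

\title{The free $p$-rank of products of odd spheres\\ and of Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a product of $k$ spheres of odd dimensions at most $n$. The rank
conjecture asserts that $r\leq k$ whenever $(\mathbb{Z}/p)^{r}$ acts freely on
$X$. We prove it for $p>2n$, whatever the number of spheres, and for odd
$p>2^{k-1}$, whatever their dimensions. The general range known before was
$p>3\dim X$. No assumption is made on the action in homology. It also follows
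that the free $p$-rank of a compact connected Lie group with Coxeter number $h$
equals its rank for $p>4h-2$.

\begin{description}
\item[2020 Mathematics Subject Classification:] 57S17; 55N91; 57T10

\item[Key words and phrases:] Rank conjecture, products of spheres, Lie groups,
Koszul complex, Hochschild cohomology
\end{description}
\end{abstract}

\section{Introduction}

In 1944 P. A. Smith showed that $\mathbb{Z}/p\times\mathbb{Z}/p$ cannot act
freely on a sphere \cite{S}. The work of Conner \cite{Co} and Heller \cite{He}
on products of two spheres led to the \textsl{rank conjecture}: if
$(\mathbb{Z}/p)^{r}$ acts freely on $S^{n_{1}}\times\cdots\times S^{n_{k}}$,
then $r\leq k$. For odd $p$ and spheres of equal dimension it was proved by
Carlsson \cite{Ca} and Adem--Browder \cite{AB}. For arbitrary dimensions Hanke
\cite{H} proved it when $p>3(n_{1}+\cdots+n_{k})$. His bound grows both with the
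number of spheres and with their dimensions. We show that, for odd spheres,
either dependence can be removed; see Theorems A and B in \S 1.2.

Throughout, $p$ is an odd prime, $E$ is an elementary abelian $p$-group, and $X$
is a finite $E$-CW complex. Coefficients are in $\Fp$ unless others are
displayed. The \textsl{free $p$-rank} of a manifold is the largest rank of an
elementary abelian $p$-group acting smoothly and freely on it.

\subsection{Preliminaries in equivariant cohomology}

Write $\rho(E,X)$ for the largest rank of an isotropy group of the action, so
that the action is free exactly when $\rho(E,X)=0$. The next result is due to
Quillen \cite{Q}.

\head{Lemma 1.1.} \textsl{The ring $H_{E}^{\ast}(X)$ is a finitely generated
$H^{\ast}(BE)$-module. Its Krull dimension, and the order of the pole of its
Poincar\'{e} series at $1$, are both equal to $\rho(E,X)$.}\done

\bigskip

In the rest of \S 1.1 assume that
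\begin{equation}
H^{\ast}(X;\Zp)=\Lambda(x_{1},\cdots,x_{k}),\qquad \deg x_{i}=n_{i}\text{ odd},
\quad n_{1}\leq\cdots\leq n_{k}=n. \label{ext}
\end{equation}
Let $L\cong\Zp^{k}$ be the module of indecomposables of this ring, and let
$E_{0}\subseteq E$ be the kernel of the action on $L$. An element of $E_{0}$
acts on the torsion free module (\ref{ext}) unipotently and with finite order,
hence trivially. Let $d$ be the dimension of the space of coinvariants
$(L/pL)_{E}$. The following count is of the kind used in \cite{AB}.

\head{Lemma 1.2.} $d+\rk(E/E_{0})\leq k$.

\head{Proof.} Suppose that $L\otimes\mathbb{Q}$ has $a$ trivial and $b$
nontrivial irreducible summands. Then $k=a+b(p-1)\geq a+2b$. The group $E$ acts
on each nontrivial summand through a group of order $p$, so
$\rk(E/E_{0})\leq b$. Filter $L$ by pure submodules with rationally irreducible
quotients. Each quotient is $\Zp$, or is free of rank one over the discrete
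valuation ring $\Zp[\zeta_{p}]$. In both cases its mod $p$ coinvariants have
dimension one. Hence $d\leq a+b$.\done

\bigskip

Put $r=\rk E_{0}$ and identify $E_{0}$ with the $p$-torsion of a torus $T$ of
rank $r$. On $Y=X\times_{E_{0}}T$ we have commuting actions of $E$ and $T$,
through the first and the second factor respectively. Moreover
$H_{T}^{\ast}(Y)=H_{E_{0}}^{\ast}(X)$.

\head{Lemma 1.3.} \textsl{The ring $H^{\ast}(Y)$ is an exterior algebra on
generators of odd degrees at most $n$. Its space $V$ of indecomposables lies in
an exact sequence of $E$-modules}
\begin{equation}
0\rightarrow H^{1}(T/E_{0})\rightarrow V\rightarrow L/pL\rightarrow0.
\label{V}
\end{equation}

\noindent\textbf{Proof.} The Serre spectral sequence of
$X\rightarrow Y\rightarrow T/E_{0}$ over $\Zp$ has second page
$H^{\ast}(T/E_{0};\Zp)\otimes H^{\ast}(X;\Zp)$, which is free of rank
$2^{k+r}$. The space
$H^{\ast}(Y;\mathbb{Q})=H^{\ast}(X\times T;\mathbb{Q})^{E_{0}}$ also has
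dimension $2^{k+r}$. So all differentials vanish. Lifts of the $x_{i}$ have
square zero because $p$ is odd, and the assertions follow on reducing mod
$p$.\done

\subsection{The main results}

\noindent\textbf{Theorem A.} \textsl{Suppose that $H^{\ast}(X;\Zp)$ is an
exterior algebra on $k$ generators of odd degrees at most $n$. If $p>2n$, then}
\[
\rk E\leq k+\rho(E,X).
\]
\textsl{In particular, $\rk E\leq k$ if the action is free.}

\head{Theorem B.} \textsl{Suppose that $H^{\ast}(X;\Fp)$ is an exterior algebra
on $k$ generators of odd degrees. If $p>2^{k-1}$, then the same conclusions
hold.}

\bigskip

The bound is attained: $(\mathbb{Z}/p)^{k}$ acts freely on any product of $k$
odd spheres. For example, Theorem A gives the free $p$-rank of
$(S^{1})^{a}\times(S^{3})^{b}\times(S^{5})^{c}$ for all $a,b,c$ and all
$p\geq11$. Theorem B gives that of any product of three odd spheres for
$p\geq5$, and of any product of four for $p\geq11$.

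\head{Corollary 1.4.} \textsl{Let $G$ be a compact connected nonabelian Lie
group, and let $h$ be the largest Coxeter number of its simple factors. If
$p>4h-2$, then the free $p$-rank of the manifold $G$ equals the rank of $G$.}

\head{Proof.} We have $p>\max\{5,h\}$, so $H^{\ast}(G;\mathbb{Z})$ has no
$p$-torsion \cite{B}. Thus (\ref{ext}) holds with $k=\rk G$ and $n=2h-1$, and
Theorem A applies. The $p$-torsion of a maximal torus acts freely by
translations.\done

\bigskip

In Table 1 the conclusion of Corollary 1.4 holds for all $p>p_{0}$. The entries
for $G_{2},F_{4},E_{6},E_{7}$ come from Theorem B. The last row is the threshold
that occurs in \cite{H}.

\begin{center}
Table 1. Primes for which the free $p$-rank of $G$ is $\rk G$\smallskip

\begin{tabular}{l||l|l|l|l|l|l|l}\hline
$G$ & $SU(m)$ & $Sp(m)$ & $G_{2}$ & $F_{4}$ & $E_{6}$ & $E_{7}$ & $E_{8}$\\
\hline\hline
$p_{0}$ & $4m-2$ & $8m-2$ & $2$ & $8$ & $32$ & $64$ & $118$\\\hline
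$3\dim G$ & $3m^{2}-3$ & $6m^{2}+3m$ & $42$ & $156$ & $234$ & $399$ & $744$\\
\hline
\end{tabular}
\end{center}

These results do not prove the whole rank conjecture. They say nothing about
$p=2$, about the primes $p\leq\min\{2n,2^{k-1}\}$, or about products with an
even dimensional factor.

The difficulty in Theorem A is that mod $p$ cochains behave like a strictly
commutative algebra only in a range of degrees of the order of $p$, while
$\dim X$ is unbounded. Section \S 2 overcomes this: a deformation of an exterior
algebra cannot be acyclic if it has an augmentation in weights below $2n$.
Section \S 3 shows that the existence of such an augmentation costs at most $d$
polynomial equations. Theorems A and B are proved in Section \S 4, and Section
\S 5 compares them with earlier work.

\section{Deformations of exterior algebras}

In this section $\kappa$ is a field of odd characteristic, and complexes are
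$\mathbb{Z}/2$-graded. Let $\Lambda=\Lambda(V)$ be the exterior algebra on a
finite dimensional odd vector space $V$, which is graded by a \textsl{weight}
with values in $\{1,\cdots,n\}$. Then $\Lambda$ is graded both by weight and by
word \textsl{length}. Let $\varepsilon:\Lambda\rightarrow\kappa$ be the
augmentation and $\bL$ its kernel.

\subsection{The Hochschild complex}

For $M=\Lambda$ or $\bL$ consider the normalized Hochschild complex
\[
C^{q}(M)=\operatorname{Hom}(\bL^{\otimes q},M),\qquad
\delta:C^{q}(M)\rightarrow C^{q+1}(M).
\]
A cochain in $C^{q}(M)$ has \textsl{type} $(w,h)$ if it lowers the total weight
by $w$ and raises the total length by $h-q$. A sum of such cochains, for various
$q$, is also said to have type $(w,h)$. For a fixed $w>0$ only finitely many $q$
occur, and all of them are positive.

The product $\mu$ of $\Lambda$ has type $(0,2)$. The differential $\delta$ takes
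type $(w,h)$ to type $(w,h+1)$. Inserting a cochain of type $(w,h)$ into one of
type $(w^{\prime},h^{\prime})$ gives one of type
\begin{equation}
(w+w^{\prime},\,h+h^{\prime}-1). \label{type}
\end{equation}

\noindent\textbf{Lemma 2.1.} \textsl{The cohomology of $C^{\ast}(\Lambda)$
vanishes in types with $h<0$. That of $C^{\ast}(\bL)$ vanishes in types with
$h\leq0$.}

\head{Proof.} The algebra $\Lambda$ is Koszul \cite{P}: it has a free bimodule
resolution whose $q$-th term is generated in length $q$. So a nonzero class of
type $(w,h)$ is represented by a map from these generators to the length $h$
part of $M$.\done

\subsection{Truncated augmentations}

Filtrations are increasing and exhaustive, and are indexed by $w\geq0$.

\head{Theorem 2.2.} \textsl{Let $\mathcal{A}^{\prime}\rightarrow\mathcal{A}$ be
a map of filtered unital differential algebras over $\kappa$. Suppose that}

\textsl{i) $\gr\mathcal{A}$ is quasi-isomorphic to $\Lambda$ as a weight graded
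differential algebra;}

\textsl{ii) $F_{w}\mathcal{A}^{\prime}\rightarrow F_{w}\mathcal{A}$ is a
quasi-isomorphism for $w<2n$;}

\textsl{iii) there is a map of unital differential algebras
$\mathcal{A}^{\prime}\rightarrow\kappa$.}

\noindent\textsl{Then $H(\mathcal{A})\neq0$.}

\head{Proof.} \textbf{Step 1: a small model.} Split the filtration of
$\mathcal{A}$ linearly. Its differential is then a weight lowering, hence
locally nilpotent, perturbation of that of $\gr\mathcal{A}$. Homological
perturbation \cite{GLS,LH} gives a strictly unital $A_{\infty}$-structure $m$ on
$\Lambda$, and a strictly unital filtered $A_{\infty}$-quasi-isomorphism
$(\Lambda,m)\rightarrow\mathcal{A}$. By i) we may take
\[
m=\mu+m^{(1)}+m^{(2)}+\cdots,
\]
where $m^{(w)}\in C^{\ast}(\Lambda)$ lowers weight by $w$. The operation $m_{q}$
with $q$ inputs has the parity of $q$, and parity in $\Lambda$ is length mod
$2$. So $m$ has only components with $h$ even. It suffices to show that $1$ is
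not in the image of the differential $m_{1}$.

\textbf{Step 2: the augmentation.} We claim that $m$ can be chosen with
\begin{equation}
\varepsilon\circ m=0\text{ on all tensors in }\bL^{\otimes q}
\text{ of weight}<2n,\quad q\geq1. \label{aug}
\end{equation}
Strictly unital $A_{\infty}$-maps from $(\Lambda,m)$ to a differential algebra
are the same as maps of differential algebras from the unital cobar
construction $\Omega$. This is the tensor algebra on shifts of the spaces
$\bL^{\otimes q}$, $q\geq1$. Let $\Omega^{\prime}\subset\Omega$ be the
differential subalgebra on the generators of weight $<2n$. Ordering the
generators by weight, and then by $q$, shows that $\Omega^{\prime}$ is built by
attaching free cells in filtrations $<2n$. By ii) the map
$\Omega^{\prime}\rightarrow\mathcal{A}$ lifts up to homotopy to
$\mathcal{A}^{\prime}$. By iii) there is therefore a map
$\Omega^{\prime}\rightarrow\kappa$.

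Such a map consists of functionals
$\varphi_{q}:\bL^{\otimes q}\rightarrow\kappa$ in weights $<2n$, satisfying in
these weights the equations of a strictly unital $A_{\infty}$-map. Extend them
by zero. Put $\Phi=\operatorname{id}+\sum_{q}\varphi_{q}\cdot1$, and replace $m$
by the unique structure that makes $\Phi$ an isomorphism from the old structure
to the new one. As $\Phi-\operatorname{id}$ lowers weight, the new structure
still begins with $\mu$. Since $\varepsilon\circ\Phi=\varphi$, it satisfies
(\ref{aug}).

\textbf{Step 3: a normal form.} Call a type $(w,h)$ \textsl{good} if
\begin{equation}
w+nh\geq2n, \label{good}
\end{equation}
and \textsl{bad} otherwise. By induction on $w$ we change $m$, keeping
(\ref{aug}), so that $m^{(1)},\cdots,m^{(w)}$ have only good components.

Suppose this has been done below $w$. The $A_{\infty}$-relations express
$\delta m^{(w)}$ as a signed sum of insertions of $m^{(w^{\prime})}$ into
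$m^{(w-w^{\prime})}$, with $0<w^{\prime}<w$. By (\ref{type}) and (\ref{good}),
every component of this sum has a type $(w,h^{\prime})$ with
$w+nh^{\prime}\geq3n$. Let $b$ be a component of $m^{(w)}$ of bad type $(w,h)$.
Then $\delta b$ is the component of $\delta m^{(w)}$ of type $(w,h+1)$, and
$w+n(h+1)<3n$. Hence $\delta b=0$. There are two cases.

\begin{quote}
a) $w<2n$. Since $h<2$ and $h$ is even, we have $h\leq0$. By (\ref{aug}), $b$
takes values in $\bL$. Lemma 2.1 gives $b=\delta\psi$ with
$\psi\in C^{\ast}(\bL)$.

b) $w\geq2n$. Then $h<0$, and Lemma 2.1 gives $b=\delta\psi$ with
$\psi\in C^{\ast}(\Lambda)$.
\end{quote}

In both cases we take $\psi$ of type $(w,h-1)$. As $h-1$ is odd, its components
have the parities required of an $A_{\infty}$-map. Transport $m$ along
$\operatorname{id}\pm\psi$. With the appropriate sign this subtracts $b$ from
$m^{(w)}$, and it leaves $\mu,m^{(1)},\cdots,m^{(w-1)}$ unchanged. In both cases
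$\varepsilon\circ\psi$ vanishes in weights $<2n$, so (\ref{aug}) is preserved.
Removing the finitely many bad components of $m^{(w)}$ in this way completes the
inductive step. We stop when $w$ reaches the top weight of $\Lambda$.

\textbf{Step 4: the unit.} Consider $\varepsilon\circ m_{1}$ on the monomials of
length $\ell\geq1$ and weight $w$. It is part of a component of $m$ of type
$(w,1-\ell)$. Since $w\leq\ell n$, we have $w+n(1-\ell)\leq n$, so this type is
bad. Therefore $\varepsilon\circ m_{1}$ vanishes on $\bL$. Also $m_{1}(1)=0$.
Thus $1$ is a cycle that is not a boundary.\done

\section{The equivariant cochain algebra}

We now work in the derived $\infty$-category of $\Fp$, with cohomological
grading. An \textsl{algebra} means an $\mathbb{E}_{1}$-algebra, and a
\textsl{commutative algebra} means an $\mathbb{E}_{\infty}$-algebra \cite{L}.
Cochains of spaces are commutative algebras. So are evenly graded commutative
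rings, taken with zero differential.

A filtered object is a sequence $F_{0}\rightarrow F_{1}\rightarrow\cdots$, and
$|F|$ denotes its colimit. Filtered objects carry the Day tensor product. The
functor $\gr$ is symmetric monoidal, preserves colimits and detects
equivalences. We write $M(w)$ for the filtered object equal to $0$ below
filtration $w$ and to $M$ from there on. An unfiltered algebra is given the
constant filtration.

\subsection{Skeleta and obstructions}

Let $S$ be a commutative algebra, and let $B$ be a filtered $S$-algebra with
$F_{0}B=S$. We define filtered algebras $B^{(w)}$ with maps
$B^{(w)}\rightarrow B$ that are equivalences in filtrations $\leq w$. Put
$B^{(0)}=S$ and
\[
M_{w}(B)=\operatorname{cofib}(F_{w}B^{(w-1)}\rightarrow F_{w}B).
\]
With $\mathbb{T}$ denoting the free $S$-algebra, let $B^{(w)}$ be the pushout of
\[
S\leftarrow\mathbb{T}(M_{w}(B)[-1](w))\rightarrow B^{(w-1)}.
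\]
The canonical nullhomotopy of $M_{w}(B)[-1]\rightarrow F_{w}B$ gives the map
$B^{(w)}\rightarrow B$. The pushout leaves the filtrations $<w$ unchanged. In
filtration $w$ it cones off $M_{w}(B)[-1]$, because the product of a new cell
with anything of positive weight has weight $>w$. So
$F_{w}B^{(w)}\simeq F_{w}B$, as required.

The construction is functorial, and commutes with $\gr$ and with extension of
scalars. Applying the bar construction to the cells of $\gr B$ gives a natural
equivalence
\begin{equation}
M_{w}(B)[1]\simeq(S\otimes_{\gr B}S)_{w},\qquad w\geq1, \label{bar}
\end{equation}
where the subscript denotes the weight. Call $B$ \textsl{odd} if each
$M_{w}(B)$ is a finite free $S$-module on generators of odd degrees.

\head{Lemma 3.1.} \textsl{Let $B$ be odd, and let $N$ be an $S$-algebra with
cohomology in even degrees. Suppose that there is an $S$-algebra map
$B^{(w-1)}\rightarrow N$. Then it is unique up to homotopy, and it extends to
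$B^{(w)}$ if and only if the composite}
\[
o_{w}(B,N):M_{w}(B)[-1]\rightarrow F_{w}B^{(w-1)}\rightarrow N
\]
\textsl{is null. The homotopy class $o_{w}(B,N)$ is natural in $S$, $B$ and
$N$.}

\head{Proof.} Extensions of a map from $B^{(i-1)}$ to $B^{(i)}$ correspond to
nullhomotopies of $M_{i}(B)[-1]\rightarrow N$. If there are any, their homotopy
classes form a torsor under $[M_{i}(B),N]$, which is zero by parity. This proves
the criterion, and uniqueness follows by induction. Naturality follows from
uniqueness and the functoriality of the skeleta.\done

\head{Example 3.2.} Suppose that $\gr B\simeq S\otimes\Lambda(V)$, where $V$ is
finite dimensional and lies in positive odd degrees, and where weight equals
degree on $V$. Then
\[
\Gamma=\operatorname{Tor}^{\Lambda(V)}(\Fp,\Fp)
\]
is the divided power algebra on $\operatorname{Tor}_{1}=V[1]$. Its product is
induced by the multiplication
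$\Lambda(V)\otimes\Lambda(V)\rightarrow\Lambda(V)$. By (\ref{bar}),
$M_{w}(B)=S\otimes\Gamma_{w}[-1]$. A monomial of weight $w$ and length $\ell$
gives a generator of degree $w-\ell+1$. This number is odd and at most $w$. In
particular $B$ is odd.\done

\subsection{The Koszul algebra of the torus}

Let $R=C^{\ast}(BT)$, so that $H^{\ast}(R)=\Fp[t_{1},\cdots,t_{r}]$. Let
$P=\Fp[u_{1},\cdots,u_{r}]$ with $\deg u_{i}=2$ and with zero differential. We
put an algebra structure on the Koszul complex of the elements $t_{i}-u_{i}$.
Property iii) below is the amount of commutativity that we shall need.

\head{Lemma 3.3.} \textsl{There is a filtered algebra $K$ over $S=R\otimes P$
such that}

\textsl{i) $\gr K\simeq S\otimes\Lambda(e_{1},\cdots,e_{r})$, where each $e_{i}$
has degree and weight $1$;}

\textsl{ii) as an $S$-module, $|K|$ is the tensor product of the cofibres of
multiplication by $t_{1}-u_{1},\cdots,t_{r}-u_{r}$;}

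\textsl{iii) there is an $S$-algebra map
$(K\otimes_{S}K)^{(p-1)}\rightarrow|K|$.}

\head{Proof.} The group $\Delta\subset\mathbb{Z}_{p}^{\times}$ of $(p-1)$-st
roots of unity acts on $(\mathbb{Z}/p^{\infty})^{r}$, and hence on
$R\simeq C^{\ast}(B(\mathbb{Z}/p^{\infty})^{r})$. It acts on $H^{2}(R)$ by a
faithful character $\chi$. Let it act on the $u_{i}$ and the $e_{i}$ by $\chi$
as well. We construct $K$ equivariantly. Since $|\Delta|$ is prime to $p$, a
cell can be attached equivariantly along any eigenclass.

Take $r=1$ first. By Example 3.2, $\Lambda(e)^{(w)}$ is obtained from
$\Lambda(e)^{(w-1)}$ by attaching one cell along a class $c_{w}$ of degree $2$,
weight $w$ and character $\chi^{w}$. Here $c_{1}=0$. We build filtered algebras
$K^{(w)}$ with $\gr K^{(w)}\simeq S\otimes\Lambda(e)^{(w)}$.

For $K^{(1)}$ attach a cell in filtration $1$ along $t-u\in H^{2}(S)$. Let
$w\geq2$ and suppose that $K^{(w-1)}$ is given. Then $F_{w-1}K^{(w-1)}$ is the
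cofibre of $t-u$, whose cohomology is even. So $c_{w}$ lifts from
$H^{2}(\gr_{w}K^{(w-1)})$ to $H^{2}(F_{w}K^{(w-1)})$. Choose a lift of character
$\chi^{w}$ and attach a cell along it. The colimit $K$ satisfies i) and ii). For
general $r$ take the tensor product of $r$ copies.

By ii) we have $H^{\ast}(|K|)=P$, so Lemma 3.1 applies to $B=K\otimes_{S}K$ and
$N=|K|$. By Example 3.2, $M_{w}(B)$ is free on generators of degree $1$ and
character $\chi^{w}$. The obstruction $o_{w}(B,N)$ sends them to $H^{2}(|K|)$,
which has character $\chi$. It is equivariant by naturality, so it vanishes for
$2\leq w\leq p-1$. For $w=1$ its values are the classes $t_{i}-u_{i}$, which are
zero in $H^{2}(|K|)$. This proves iii).\done

\bigskip

For an evenly graded commutative $P$-algebra $Q$ put $K_{Q}=K\otimes_{P}Q$. The
sequence $t_{i}-u_{i}$ is regular in $Q[t_{1},\cdots,t_{r}]$. Hence the unit
\begin{equation}
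Q\rightarrow|K_{Q}| \label{unit}
\end{equation}
is an equivalence, and $t_{i}$ acts on $H^{\ast}(|K_{Q}|)=Q$ as $u_{i}$.

\subsection{The obstructions for $Y$}

Assume (\ref{ext}), and let $Y$ and $V$ be as in Lemma 1.3. The cochains of the
fibres of $Y_{hT}\rightarrow BT$ form a local system of commutative algebras on
$BT$. Its truncations $\tau^{\leq w}$ form a multiplicative filtration. Since
$BT$ is simply connected, the associated graded is the constant system
$H^{\ast}(Y)$. Taking derived sections gives a filtered commutative $R$-algebra
$A$ with
\[
|A|=C^{\ast}(Y_{hT}),\qquad\gr A\simeq R\otimes\Lambda(V).
\]
The group $E$ acts on the filtered $R$-algebra $A$. By Example 3.2, $A$ is odd.
When it is defined, $o_{w}(A,|K_{Q}|)$ amounts to a linear map
$\Gamma_{w}\rightarrow Q$.

\head{Lemma 3.4.} \textsl{Let $Q$ be a graded quotient of $P$, and let
$1\leq w<p$. Suppose that there is an $R$-algebra map
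$A^{(w-1)}\rightarrow|K_{Q}|$. Then $o_{w}(A,|K_{Q}|)$ vanishes on the monomials
of length at least $2$ in $\Gamma_{w}$.}

\head{Proof.} Extend scalars to $S=R\otimes Q$, keeping the notation $A$. All
tensor products in this proof are over $S$.

We first construct a map of filtered algebras $A^{(w-1)}\rightarrow K_{Q}$.
Suppose that it has been defined on $A^{(i-1)}$, where $i<w$. A generator of
$M_{i}(A)$ has degree $j\leq i$, and the obstruction to extending over it lies
in $H^{j+1}(F_{i}K_{Q})$. By Lemma 3.3 i), the cofibre of
$F_{i}K_{Q}\rightarrow|K_{Q}|$ has cohomology in degrees $>i$. So this group
injects into $H^{j+1}(|K_{Q}|)$. There the obstruction becomes a value of
$o_{i}(A,|K_{Q}|)$, which is zero by hypothesis and Lemma 3.1. Thus the map
exists.

Put $B=A^{(w-1)}\otimes A^{(w-1)}$. By (\ref{bar}) and the K\"{u}nneth formula,
$B$ is odd, and $M_{w}(B)[1]$ is free on
\begin{equation}
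\bigoplus\nolimits_{0<i<w}\Gamma_{i}\otimes_{\Fp}\Gamma_{w-i}. \label{mix}
\end{equation}
The map just constructed, together with Lemma 3.3 iii), gives
\[
B^{(w)}\rightarrow(K_{Q}\otimes K_{Q})^{(w)}\rightarrow|K_{Q}|.
\]
Hence $o_{w}(B,|K_{Q}|)=0$.

On the other hand, $A$ is commutative, so the composite
$B\rightarrow A\otimes A\rightarrow A$ is a map of filtered algebras. On
(\ref{mix}) it induces the product of $\Gamma$. By naturality,
$o_{w}(A,|K_{Q}|)$ vanishes on the decomposable elements of $\Gamma_{w}$. A
monomial in $\Gamma_{w}$ involves only divided powers of order $\leq w<p$. It is
therefore decomposable as soon as its length is at least $2$.\done

\head{Theorem 3.5.} \textsl{There is an ideal $J\subset P$, generated by at most
$d$ homogeneous elements of positive degree, and an $R$-algebra map
$A^{(p-1)}\rightarrow|K_{P/J}|$.}

\head{Proof.} Start with $J_{0}=0$. Let $1\leq w<p$, and suppose that
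$A^{(w-1)}$ maps to $|K_{Q}|$ for $Q=P/J_{w-1}$. By Lemma 3.4 the next
obstruction is a linear map
\[
f_{w}:V_{w}\rightarrow Q^{w+1}.
\]
It is $E$-invariant by naturality.

The map $f_{1}$ is, up to sign, the transgression
$H^{1}(Y)\rightarrow H^{2}(BT)$. It vanishes on $H^{1}(T/E_{0})$, because
$(T/E_{0})_{hT}=BE_{0}$ and $H^{2}(BT)\rightarrow H^{2}(BE_{0})$ is injective.
By (\ref{V}), each $f_{w}$ thus factors through the degree $w$ part of
$(L/pL)_{E}$.

Form $J_{w}$ by adjoining to $J_{w-1}$ lifts of the values of $f_{w}$ on a basis
of this part. By Lemma 3.1, $A^{(w)}$ maps to $|K_{P/J_{w}}|$. The ideal
$J=J_{p-1}$ has at most $d$ generators.\done

\section{The rank of the isotropy groups}

\subsection{Spheres of bounded dimension}

\noindent\textbf{Proof of Theorem A.} Let $\kappa=\overline{\mathbb{F}}_{p}$.
Identify $H^{\ast}(BT)$ with $P$ by $t_{i}\mapsto u_{i}$. Let $I\subset P$ be
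the kernel of $H^{\ast}(BT)\rightarrow H_{T}^{\ast}(Y)$, and let $J$ be the
ideal of Theorem 3.5. We show that their zero sets in $\kappa^{r}$ satisfy
\begin{equation}
Z(J)\subseteq Z(I). \label{zero}
\end{equation}

Take $a=(a_{1},\cdots,a_{r})\in Z(J)$. Let $\mathbb{K}=\kappa[\sigma^{\pm1}]$
with $\deg\sigma=2$, made into a $P/J$-algebra by $u_{i}\mapsto a_{i}\sigma$.
Put $N=|K_{\mathbb{K}}|$, an algebra over $R\otimes\mathbb{K}$. Consider the map
of filtered $\mathbb{K}$-algebras
\[
\mathcal{A}^{\prime}=A^{(p-1)}\otimes_{R}N^{\mathrm{op}}\longrightarrow
\mathcal{A}=A\otimes_{R}N^{\mathrm{op}},
\]
where the filtrations come from the first factors. By (\ref{unit}) we have
$N\simeq\mathbb{K}$ as a $\mathbb{K}$-algebra. The three hypotheses of Theorem
2.2 hold:

\begin{quote}
i) $\gr\mathcal{A}\simeq\Lambda(V)\otimes\mathbb{K}$, and $V$ has weights at
most $n$.

ii) The map is an equivalence in filtrations $\leq p-1$, and $p>2n$.

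iii) Theorem 3.5 gives an $R$-algebra map $A^{(p-1)}\rightarrow N$. Left and
right multiplication make $N$ a module over $\mathcal{A}^{\prime}$. This gives a
$\mathbb{K}$-algebra map
$\mathcal{A}^{\prime}\rightarrow\operatorname{End}_{\mathbb{K}}(N)\simeq
\mathbb{K}$.
\end{quote}

\noindent Filtered $\mathbb{K}$-algebras are modelled by filtered
$\mathbb{Z}/2$-graded differential algebras over $\kappa$. With a cofibrant
model for $\mathcal{A}^{\prime}$, both maps are strict. So Theorem 2.2 gives
$H^{\ast}(\mathcal{A})\neq0$.

Now let $g\in I$ be homogeneous of degree $2j$. Its image in
$H^{\ast}(\mathcal{A})$ is zero when computed through $A$, and is
$g(a)\sigma^{j}$ when computed through $N$. Since $\sigma$ is invertible and
$1\neq0$, we get $g(a)=0$. This proves (\ref{zero}).

The cone $Z(J)$ contains the origin and is cut out by at most $d$ equations, so
$\dim Z(J)\geq r-d$. The ring $H_{T}^{\ast}(Y)=H_{E_{0}}^{\ast}(X)$ is finite
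over $P/I$, so $\dim Z(I)=\rho(E_{0},X)$ by Lemma 1.1. With Lemma 1.2 we obtain
\[
\rho(E,X)\geq\rho(E_{0},X)\geq\rk E_{0}-d\geq\rk E-k.
\]
This completes the proof.\done

\subsection{A bounded number of spheres}

For Theorem B we work in the $\infty$-category of complexes over $\Fp$ with an
$E$-action. Equivalences are detected on underlying complexes, and
$C=C^{\ast}(X)$ is a commutative algebra. Let $n_{1}\leq\cdots\leq n_{k}$ be the
degrees of the exterior generators of $H^{\ast}(X)$.

\head{Lemma 4.1.} \textsl{If $p>2^{k-1}$, there are $E$-complexes
$\Fp=M_{0},M_{1},\cdots,M_{k}\simeq C$ and cofibre sequences}
\begin{equation}
M_{j-1}[-n_{j}-1]\rightarrow M_{j-1}\rightarrow M_{j},\qquad1\leq j\leq k.
\label{cof}
\end{equation}

\noindent\textbf{Proof.} Put $W_{0}=0$ and $W_{j}=2^{j-1}$ for $j\geq1$. Then
$w_{j}=W_{j}-W_{j-1}$ equals $\max\{1,W_{j-1}\}$. We choose exterior generators
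$x_{j}$ of degree $n_{j}$ and construct filtered commutative algebras $B_{j}$,
with equivariant algebra maps $B_{j}\rightarrow C$, such that

\begin{quote}
$(\ast_{j})$ for $W_{j}\leq i<p$, the map
$H^{\ast}(F_{i}B_{j})\rightarrow H^{\ast}(X)$ is an isomorphism onto
$\Lambda_{j}=\Lambda(x_{1},\cdots,x_{j})$.
\end{quote}

\noindent The $E$-complexes $F_{i}B_{j}$ in this range are then all equivalent
under the transition maps, and we call them $M_{j}$. Begin with $B_{0}=\Fp$.

Given $B_{j-1}$, the cofibre $D$ of $M_{j-1}\rightarrow C$ has cohomology
$H^{\ast}(X)/\Lambda_{j-1}$, which starts in degree $n_{j}$. Since $E$ is a
$p$-group,
\[
H^{n_{j}}(E;D)=H^{n_{j}}(D)^{E}\neq0.
\]
Choose a nonzero element of this group, and a representative $x_{j}$ of it in
$H^{n_{j}}(X)$. The decomposables of this degree lie in $\Lambda_{j-1}$, so
$x_{1},\cdots,x_{j}$ is part of a system of exterior generators. The boundary of
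the chosen element is an equivariant map
$c:\Fp[-n_{j}-1]\rightarrow M_{j-1}$, equipped with a nullhomotopy in $C$.

Regard $c$ as a map to $F_{w_{j}}B_{j-1}$. Let $B_{j}$ be the pushout of
commutative algebras
\[
\Fp\leftarrow\operatorname{Sym}(\Fp[-n_{j}-1](w_{j}))\rightarrow B_{j-1},
\]
where $\operatorname{Sym}$ is the free commutative algebra. The nullhomotopy
gives the map $B_{j}\rightarrow C$. Since $c$ is nullhomotopic in $B_{j}$, we
also get an equivariant map of filtered $B_{j-1}$-modules
\begin{equation}
\operatorname{cofib}\bigl(c:B_{j-1}[-n_{j}-1](w_{j})\rightarrow B_{j-1}\bigr)
\longrightarrow B_{j}. \label{cell}
\end{equation}

Forget the action. Then $c$ is null, since $H^{\ast}(M_{j-1})$ injects into
$H^{\ast}(X)$. Hence
\[
B_{j}\simeq B_{j-1}\otimes\operatorname{Sym}(\Fp[-n_{j}](w_{j})),
\]
and the new generator maps to $\pm x_{j}$ modulo $\Lambda_{j-1}$. As $n_{j}$ is
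odd, the $m$-th summand of $\operatorname{Sym}$ computes the homology of the
symmetric group $\Sigma_{m}$ with coefficients in the sign representation. It is
zero for $2\leq m<p$. For $m\geq p$ it starts in filtration $mw_{j}\geq p$. So
(\ref{cell}) is an equivalence in filtrations $<p$.

If $W_{j}\leq i<p$, then both $F_{i-w_{j}}B_{j-1}$ and $F_{i}B_{j-1}$ are
$M_{j-1}$. This gives (\ref{cof}) and $(\ast_{j})$. Finally, $(\ast_{k})$ and
$W_{k}<p$ give $M_{k}\simeq C$.\done

\head{Proof of Theorem B.} Let $P_{j}(z)$ be the Poincar\'{e} series of
$H^{\ast}(E;M_{j})$. The long exact sequence of (\ref{cof}) gives the
coefficientwise inequality $P_{j-1}\leq z^{n_{j}+1}P_{j-1}+P_{j}$. Iterating it,
we find $P_{j-1}\leq P_{j}/(1-z^{n_{j}+1})$. Therefore
\[
\frac{1}{(1-z)^{\rk E}}=P_{0}(z)\leq
\frac{P_{k}(z)}{(1-z^{n_{1}+1})\cdots(1-z^{n_{k}+1})}.
\]
Here $P_{k}$ is the Poincar\'{e} series of $H_{E}^{\ast}(X)$. Letting $z$ tend
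to $1$ from below and using Lemma 1.1, we obtain
$\rk E\leq\rho(E,X)+k$.\done

\section{Historical remarks}

\textbf{Remark 5.1.} When the spheres have equal dimension and the action on
cohomology is trivial, all the generators transgress. Carlsson's proof \cite{Ca}
studies the ideal generated by their $k$ transgressions. Adem and Browder
\cite{AB} dealt with nontrivial actions on homology by integral representation
theory, and our use of coinvariants in Lemma 1.2 and Theorem 3.5 follows their
idea. Products of circles were treated by Yal\c{c}\i n \cite{Y}. Okutan and
Yal\c{c}\i n \cite{OY} proved the conjecture for homologically trivial actions
when the dimensions are large compared with their differences.

For unequal dimensions the generators need not transgress. The maps $f_{w}$ of
Theorem 3.5 take the place of the missing transgressions.

\head{Remark 5.2.} For almost free torus actions the corresponding inequality is
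a theorem of rational homotopy theory, due to Allday and Halperin; see
\cite{AP}. Hanke \cite{H} carried that argument over to large primes by tame
homotopy theory, and his paper is the closest to ours. His theorem also allows
even spheres, and bounds the rank by the number of odd ones.

The strategy of producing one equation for each odd generator comes from these
works. So does the use of commutativity in a range that grows with $p$. Our
proof of Theorem B measures that range by the number of factors in a product,
and so does not depend on degrees. In the proof of Theorem A commutativity is
needed only below weight $2n$, and Theorem 2.2 controls all higher weights by
associativity alone.

\head{Remark 5.3.} Associative structures on quotients of even ring spectra go
back to Robinson \cite{R} and Angeltveit \cite{An}. Parts i) and ii) of Lemma
3.3 are an instance of this construction. The proof of part iii) uses the
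eigenvalues of an automorphism to kill obstructions, a device developed with
torsion coefficients by Cirici and Horel \cite{CH}.

Lemma 3.4 uses the hypothesis $w<p$ twice: the character $\chi^{w}$ must differ
from $\chi$, and the divided powers must be decomposable. Both properties fail
in weight $p$, so the remaining primes require a further idea.

\end{document}
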